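\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\st}{st}
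\DeclareMathOperator{\adj}{adj}

\begin{document}

\title[Bounded classes and dense representations]{Bounded characteristic classes and rigidity of dense representations into simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a dense representation of an arbitrary group into a non-compact simple Lie group is determined, up to automorphisms, by the pull-back of any continuous bounded class of positive degree and positive seminorm, and we find the optimal separating constant. This answers a question of Farre in all degrees and for all simple groups. As an application we classify, modulo seminorm zero, the bounded volume classes of all representations into a simple group of real rank at least three other than $\PSL(4,\R)$.
\end{abstract}

\maketitle

\section{Introduction}

A continuous bounded cohomology class $\kappa\in H^n_{cb}(G)$ of a Lie group $G$ attaches to each representation $\rho:\Gamma\to G$ a class $\rho^*\kappa\in H^n_b(\Gamma)$. This class can remember much more than its image in ordinary cohomology. When $G$ is Hermitian and not of tube type, the bounded K\"ahler class determines a Zariski dense representation up to conjugation (see \cite{BI,BIW}). In degree three, the volume class of a Kleinian group detects its degenerate ends (see \cite{So}, and \cite{NS} for recent results and references).

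The case of dense representations was taken up by Farre \cite{Fa}. He proved that for a dense representation $\rho$ into $\PGL(m,\C)$ the pull-back of the bounded Borel class $\beta_m$ of \cite{BBI} has maximal seminorm. For $m=2$ he separated $\rho^*\beta_2$ from the class of a second representation $\sigma$, provided that some subgroup of $\Gamma$ is dense for $\rho$ and discrete or geometrically elementary for $\sigma$. He left open whether $\rho^*\beta_2$ is a complete invariant of a dense representation. For $m\geq 3$ his separation result concerns certain representations $\sigma$ that factor through $\PGL(2,\C)$. His proofs rest on the structure theory of Kleinian groups.

In this paper we solve the problem for every non-compact simple Lie group $G$ with trivial centre and in every degree $n\geq1$. We prove that if $\rho:\Gamma\to G$ is dense and $\sigma:\Gamma\to G$ is any representation, then either $\sigma$ differs from $\rho$ by an automorphism of $G$, or
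\begin{equation}\label{eq:intro}
\|\rho^*\kappa-\sigma^*\kappa\|\geq\|\kappa\|\qquad\text{for all }\kappa\in H^n_{cb}(G)
\end{equation}
(see Theorem \ref{thm:dense} and Corollary \ref{cor:same}). The trivial representation $\sigma$ shows that the constant is optimal. For $\PGL(m,\C)$ it follows that the Borel class determines a dense representation exactly up to conjugation and duality (Corollary \ref{cor:borel}).

These statements come from a dichotomy in which the target of $\rho$ need not be a Lie group (Theorem \ref{thm:main}). Suppose that $\rho$ maps $\Gamma$ densely into a Hausdorff topological group $J$ and that $\sigma$ is a Zariski dense representation into a simple Lie group $H$. Then either $\sigma$ extends continuously to $J$, or no class coming from $H$ can decrease the seminorm of a class coming from $J$ when it is added to it.

Allowing $J$ to be discrete lets us treat lattices too, and in higher rank this gives a complete picture for the volume class. In real rank at least three, apart from $\PSL(4,\R)$, the volume classes of two arbitrary representations are either at distance zero or at distance at least the Gromov norm, and we say exactly when the distance is zero (Theorem \ref{thm:volume}).

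The proof has two parts. First we lift $J$ to a group of means on $\Gamma$, which gives a transfer from the bounded cochains of $\Gamma$ to those of $J$. This is a version of the convex splitting by which \cite{CS} transports bounded classes along epimorphisms of discrete groups. It rests on a property of minimal idempotents found in \cite{Si,Ma}. The new point is that the transfer can be made to annihilate every class coming from $H$. A bounded cocycle of $H$ is a coboundary up to one term, which measures the displacement of a flag. That term disappears if the means asymptotically fix the flag. The second part of the proof produces such a flag whenever $\sigma$ does not extend to $J$. It is a relative version of the minimal rank argument of Gol'dsheid and Margulis \cite{GM}.

Section 2 collects what we need on bounded cohomology, semisimple groups and means. In Section 3 we construct the transfer and prove the inequality assuming that a suitable flag exists. In Section 4 we find the flag and prove the main Theorem \ref{thm:main}. Section 5 contains the applications to dense representations, to Borel classes and to volume classes.

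\section{Preliminaries}

\subsection{Bounded cohomology}
Throughout, $\Gamma$ is an arbitrary discrete group, topological groups are Hausdorff, and coefficients are real. For a topological group $J$, let $C^n_{cb}(J)$ be the space of bounded continuous functions on $J^n$, with coboundary
\begin{align*}
\delta f(g_1,\dots,g_{n+1})={}&f(g_2,\dots,g_{n+1})+\sum_{i=1}^n(-1)^if(g_1,\dots,g_ig_{i+1},\dots,g_{n+1})\\
&+(-1)^{n+1}f(g_1,\dots,g_n).
\end{align*}
Its cohomology $H^n_{cb}(J)$ carries the seminorm induced by the supremum norm. For discrete groups we write $H^n_b$. Pull-backs do not increase the seminorm, and inner automorphisms act trivially. We sometimes use the homogeneous form $\tilde f(x_0,\dots,x_n)=f(x_0^{-1}x_1,\dots,x_{n-1}^{-1}x_n)$ of a cochain.

We write $J^\delta$ for $J$ with the discrete topology, and $\kappa^\delta\in H^n_b(J^\delta)$ for the image of $\kappa\in H^n_{cb}(J)$. We use two facts about a Lie group $L$ (see \cite{Mo}, Sections 8.5 and 8.6).

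\begin{itemize}
\item[(B1)] If $R$ is a closed amenable normal subgroup, then $H^n_{cb}(L/R)\to H^n_{cb}(L)$ is an isomorphism. In particular $H^n_{cb}(L)=0$ for $n\geq1$ if $L$ is amenable.
\item[(B2)] If $\Lambda$ is a lattice in $L$, then $H^n_{cb}(L)\to H^n_b(\Lambda)$ preserves the seminorm.
\end{itemize}

\subsection{Semisimple groups and flags}
By a \emph{simple group} we mean a connected non-compact simple real Lie group with trivial centre. A \emph{semisimple group} is a finite, possibly empty, product $H=\prod H_j$ of simple groups. Its closed normal subgroups are the subproducts. Complex groups are regarded as real groups.

We identify $H$ with the identity component of $\Aut(\fh)\subset\GL(\fh)$ and give it the induced real Zariski topology. A non-empty Zariski open subset of $H$ is dense in the usual topology. A subspace of $\fh$ that is invariant under a Zariski dense subgroup is an ideal.

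Let $P=MAN$ be a minimal parabolic subgroup of $H$. We call the points of $H/P$ \emph{flags}. The following lemma is standard.

\begin{lemma}\label{lem:tau}
There are an irreducible polynomial representation $\tau:H\to\GL(V)$ on a real vector space and a line $\ell\subset V$ such that:
\begin{enumerate}
\item $hP\mapsto\tau(h)\ell$ identifies $H/P$ with a compact subset of $\bP(V)$;
\item the closure of $\R\,\tau(H)$ in $\End(V)$ contains an operator $\pi_0$ of rank one.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\fn$ be the Lie algebra of $N$ and put $d=\dim\fn$. Let $\ell=\bigwedge^d\fn$, and let $V\subset\bigwedge^d\fh$ be the span of the orbit of $\ell$. The stabilizer of $\ell$ is the normalizer of $\fn$, which is $P$. This gives (1).

For $a$ in the open positive chamber of $A$, the eigenvalue of $\tau(a)$ on $\ell$ is simple and strictly larger than the others. So the normalized powers of $\tau(a)$ converge to a projection $\pi_0$ onto $\ell$, which gives (2).

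Finally, $V$ is a direct sum of irreducible subspaces, each preserved by $\pi_0$. On one of them $\pi_0$ is non-zero. That summand contains $\ell$, so it equals $V$.
\end{proof}

Every simple group $G$ contains a cocompact lattice \cite{Bo2}. Restriction to a lattice factors through $G^\delta$, so (B2) gives
\begin{equation}\label{eq:full}
\|(\kappa|_J)^\delta\|=\|\kappa\|\qquad\text{if $\kappa\in H^n_{cb}(G)$ and $J$ is $G$ or a lattice in $G$.}
\end{equation}

\subsection{Means}
Let $\cM(\Gamma)$ be the set of means on $\Gamma$, that is, of positive linear functionals on $\ell^\infty(\Gamma)$ with value $1$ at the constant function $1$. It is convex and weak-$*$ compact. We write $\int_m f(\gamma)\,d\gamma$ for $m(f)$. The convolution of two means is defined by
$$
\int_{mm'}f(\gamma)\,d\gamma=\int_m\Big(\int_{m'}f(\gamma\gamma')\,d\gamma'\Big)d\gamma .
$$
This product is associative, and for fixed $m'$ the map $m\mapsto mm'$ is affine and continuous. The order of integration matters, and we never change it.

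The next lemma is a case of Theorem 2.6 of \cite{Ma} (see also \cite{Si}). We include a short proof.

\begin{lemma}\label{lem:idem}
Let $K\subset\cM(\Gamma)$ be a non-empty closed convex subsemigroup. There is $e\in K$ such that $e^2=e$ and $exe=e$ for all $x\in K$.
\end{lemma}

\begin{proof}
By Zorn's lemma there is a minimal non-empty closed convex set $I\subset K$ with $KI\subset I$. Let $y\in I$. The continuous affine map $x\mapsto xy$ sends $I$ to itself, so it has a fixed point by the Markov--Kakutani theorem. Its fixed points in $I$ form a closed convex set that is stable under left multiplication by $K$. By minimality, $xy=x$ for all $x,y\in I$.

Take any $e\in I$. Then $e^2=e$. For $x\in K$ we have $xe\in I$, and therefore $e(xe)=e$.
\end{proof}

\section{Recurrent flags and the transfer}

In this section $J$ is a topological group, $H$ is a semisimple group, and $\rho:\Gamma\to J$ and $\sigma:\Gamma\to H$ are homomorphisms.

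\begin{definition}
A flag $\xi\in H/P$ is \emph{recurrent over $J$} if the closure of
$$\{(\rho(\gamma),\sigma(\gamma)\xi)\ |\ \gamma\in\Gamma\}$$
in $J\times H/P$ contains $J\times\{\xi\}$.
\end{definition}

Thus every element of $J$ can be approximated by elements of $\Gamma$ that almost fix $\xi$.

\subsection{The transfer}
Suppose that $\xi$ is recurrent over $J$.

\begin{lemma}\label{lem:section}
There is a map $s:J\to\cM(\Gamma)$ such that $s(g)s(g')=s(gg')$ and
\begin{equation}\label{eq:limit}
\int_{s(g)}u(\rho(\gamma),\sigma(\gamma)\xi)\,d\gamma=u(g,\xi)
\end{equation}
for all $g,g'\in J$ and all bounded continuous functions $u$ on $J\times H/P$.
\end{lemma}

\begin{proof}
Let $K_g$ be the set of all means that satisfy (\ref{eq:limit}) in place of $s(g)$. It is closed and convex. By recurrence there is a net $(\gamma_i)$ with $\rho(\gamma_i)\to g$ and $\sigma(\gamma_i)\xi\to\xi$. Any cluster point of the Dirac masses at the $\gamma_i$ lies in $K_g$, so $K_g\neq\emptyset$.

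For $m\in K_g$ and $m'\in K_{g'}$ we have
\begin{align*}
\int_m\int_{m'}u\big(\rho(\gamma)\rho(\gamma'),\sigma(\gamma)\sigma(\gamma')\xi\big)\,d\gamma'\,d\gamma
&=\int_m u\big(\rho(\gamma)g',\sigma(\gamma)\xi\big)\,d\gamma\\
&=u(gg',\xi).
\end{align*}
Hence $K_gK_{g'}\subset K_{gg'}$. Let $e\in K_1$ be given by Lemma \ref{lem:idem}.

We claim that $eK_ge$ is a single point. Take $a,a'\in eK_ge$ and $b\in eK_{g^{-1}}e$. Both $ab$ and $ba'$ lie in $eK_1e=\{e\}$, so $a=a(ba')=(ab)a'=a'$.

Let $s(g)$ be this point. It belongs to $K_g$, and $s(g)s(g')\in eK_{gg'}e=\{s(gg')\}$.
\end{proof}

For $f\in\ell^\infty(\Gamma^n)$ define $Tf\in\ell^\infty(J^n)$ by
$$
Tf(g_1,\dots,g_n)=\int_{s(g_1)}\cdots\int_{s(g_n)}f(\gamma_1,\dots,\gamma_n)\,d\gamma_n\cdots d\gamma_1 .
$$
The last variable is integrated first. In degree zero $T$ is the identity.

\begin{lemma}\label{lem:transfer}
We have $\|Tf\|_\infty\leq\|f\|_\infty$ and $T\delta=\delta T$. Moreover $T\rho^*c=c$ for every $c\in C^n_{cb}(J)$.
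\end{lemma}

\begin{proof}
The norm bound is clear. We compare $T\delta f$ and $\delta Tf$ term by term. The first and last terms of $\delta f$ each omit one variable, and integrating that variable has no effect. In the term containing $\gamma_i\gamma_{i+1}$, first integrate the variables to the right of $\gamma_{i+1}$. The result depends on $\gamma_i$ and $\gamma_{i+1}$ only through their product. The next two integrations therefore amount to one integration against $s(g_i)s(g_{i+1})=s(g_ig_{i+1})$.

The last assertion follows by applying (\ref{eq:limit}) successively to $\gamma_n,\dots,\gamma_1$.
\end{proof}

\subsection{Cocycles of a semisimple group}

\begin{lemma}\label{lem:boundary}
Let $n\geq1$ and let $c\in C^n_{cb}(H)$ be a cocycle. There is a bounded continuous function $(h_1,\dots,h_{n-1},\eta)\mapsto b_\eta(h_1,\dots,h_{n-1})$ on $H^{n-1}\times H/P$ such that, for every flag $\xi$,
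\begin{equation}\label{eq:boundary}
c(h_1,\dots,h_n)=\delta b_\xi(h_1,\dots,h_n)+(-1)^n\big(b_{h_n\xi}-b_\xi\big)(h_1,\dots,h_{n-1}).
\end{equation}
\end{lemma}

\begin{proof}
We first find a $P$-invariant primitive of the homogeneous cocycle $\tilde c$. The Iwasawa decomposition gives a continuous $AN$-equivariant map $r:H\to AN$. The function
$$
b'(x_0,\dots,x_{n-1})=\sum_{i=0}^{n-1}(-1)^i\,\tilde c\big(r(x_0),\dots,r(x_i),x_i,\dots,x_{n-1}\big)
$$
satisfies $\delta b'=\tilde c-r^*\tilde c$. Since $AN$ is amenable, (B1) shows that the restriction of $\tilde c$ to $AN$ has a bounded continuous $AN$-invariant primitive $b''$. So $b'+r^*b''$ is a bounded continuous $AN$-invariant primitive of $\tilde c$. Averaging it over the compact group $M$, which normalizes $AN$, gives a $P$-invariant one. Call it $B_0$.

For $\eta=kP$ put $B(x_0,\dots,x_{n-1};\eta)=B_0(k^{-1}x_0,\dots,k^{-1}x_{n-1})$. This function is well defined, bounded, continuous and invariant under the diagonal action of $H$. Moreover $\delta B(\,\cdot\,;\eta)=\tilde c$ for every $\eta$. Define
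$$
b_\eta(h_1,\dots,h_{n-1})=B(x_0,\dots,x_{n-1};\eta),\qquad x_i=(h_{i+1}\cdots h_{n-1})^{-1},
$$
where $x_{n-1}=1$.

Now put $y_i=(h_{i+1}\cdots h_n)^{-1}$ for $0\leq i\leq n$. Then
$$
c(h_1,\dots,h_n)=\tilde c(y_0,\dots,y_n)=\sum_{i=0}^n(-1)^iB(y_0,\dots,\widehat{y_i},\dots,y_n;\xi).
$$
The terms with $i<n$ are the corresponding terms of $\delta b_\xi(h_1,\dots,h_n)$. Since $h_ny_i=x_i$, the term with $i=n$ equals $(-1)^nb_{h_n\xi}(h_1,\dots,h_{n-1})$. This proves (\ref{eq:boundary}).
\end{proof}

We can now prove the main result of this section.

\begin{proposition}\label{prop:main}
Suppose that there is a flag that is recurrent over $J$. Then for all $n\geq1$, $\kappa\in H^n_{cb}(J)$ and $\lambda\in H^n_{cb}(H)$,
$$
\|\rho^*\kappa+\sigma^*\lambda\|\geq\|\kappa^\delta\|=\|\rho^*\kappa\| .
$$
\end{proposition}

\begin{proof}
Let $\xi$ be recurrent and let $c$ represent $\lambda$. Pull (\ref{eq:boundary}) back by $\sigma$ and apply $T$. For fixed $\gamma_1,\dots,\gamma_{n-1}$, the function
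$$\eta\mapsto(b_\eta-b_\xi)\big(\sigma(\gamma_1),\dots,\sigma(\gamma_{n-1})\big)$$
is continuous and vanishes at $\xi$. By (\ref{eq:limit}), the last term of (\ref{eq:boundary}) is therefore killed by the first integration, the one in $\gamma_n$. Hence
$$T\sigma^*c=\delta\,(T\sigma^*b_\xi)$$
is the coboundary of a bounded cochain.

By Lemma \ref{lem:transfer}, $T$ induces a map $H^n_b(\Gamma)\to H^n_b(J^\delta)$ that does not increase the seminorm and sends $\rho^*\kappa+\sigma^*\lambda$ to $\kappa^\delta$. This proves the inequality.

Taking $\lambda=0$ gives $\|\rho^*\kappa\|\geq\|\kappa^\delta\|$. The reverse inequality holds because $\rho$ factors through $J^\delta$.
\end{proof}

\section{Existence of recurrent flags and the main theorem}

\begin{definition}
Let $\rho:\Gamma\to J$ have dense image. A homomorphism $\sigma:\Gamma\to H$ \emph{extends to $J$} if $\sigma=\bar\sigma\circ\rho$ for a continuous homomorphism $\bar\sigma:J\to H$.
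\end{definition}

In Sections 4.1 and 4.2 we make the following assumption.

\begin{itemize}
\item[$(*)$] The image of $\rho:\Gamma\to J$ is dense, the image of $\sigma:\Gamma\to H$ is Zariski dense, and none of the components $\sigma_j:\Gamma\to H_j$ extends to $J$.
\end{itemize}

\subsection{Two density lemmas}
Arguments like the next two are familiar from proofs of superrigidity (cf. \cite{Mg}).

\begin{lemma}\label{lem:local}
For every non-empty open set $U\subset J$, the set $\sigma(\rho^{-1}U)$ is Zariski dense in $H$.
\end{lemma}

\begin{proof}
Let $Z_U$ be the Zariski closure of $\sigma(\rho^{-1}U)$. After translating by an element of $\rho^{-1}U$, we may assume that $1\in U$. The Zariski topology is Noetherian. So there is a neighbourhood $U_0$ of $1$ such that $Z_U=Z_{U_0}$ for all smaller neighbourhoods $U$ of $1$. Write $Z=Z_{U_0}$. It suffices to prove that $Z=H$.

Choosing $U$ with $UU^{-1}\subset U_0$ gives $ZZ^{-1}\subset Z$, so $Z$ is a subgroup. Conjugating small neighbourhoods by $\rho(\gamma)$ shows that $\sigma(\Gamma)$ normalizes $Z$. By Zariski density $Z$ is normal in $H$, hence a subproduct.

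Suppose that $Z\neq H$. Then some $\sigma_j$ is trivial on $\rho^{-1}U_0$. Let $J_0$ be the closure of $\rho(\ker\sigma_j)$. It is a normal subgroup of $J$, and it is open because it contains the interior of $U_0$. If $\rho(\gamma)\in J_0$, then $\rho(\gamma_0^{-1}\gamma)\in U_0$ for some $\gamma_0\in\ker\sigma_j$, so $\gamma\in\ker\sigma_j$.

Thus $\Gamma\to J/J_0$ is a surjection with kernel $\ker\sigma_j$. It follows that $\sigma_j$ extends to $J$ through the discrete group $J/J_0$, contrary to $(*)$.
\end{proof}

\begin{lemma}\label{lem:goursat}
Let $\varphi:J\to\GL(E)$ be a continuous representation on a finite-dimensional real vector space. The Zariski closure $Z$ of
$$\{(\varphi(\rho(\gamma)),\sigma(\gamma))\ |\ \gamma\in\Gamma\}$$
in $\GL(E)\times H$ contains $\{1\}\times H$.
\end{lemma}

\begin{proof}
The group $Z$ is a Lie group with finitely many components. Let $\fz\subset\mathfrak{gl}(E)\oplus\fh$ be its Lie algebra. The subspace $\fz\cap\fh$ is invariant under $\sigma(\Gamma)$, so it is an ideal of $\fh$. Since $H$ is connected, it suffices to show that $\fz\cap\fh=\fh$.

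Suppose not. Then for some $j$ the projection $\fz\to\fh_j$ vanishes on $\fz\cap\fh$. It therefore factors through a map $\psi:\fz'\to\fh_j$, where $\fz'$ is the image of $\fz$ in $\mathfrak{gl}(E)$. The image of $\psi$ is an ideal of $\fh_j$. It is not zero, for otherwise $\sigma_j(\Gamma)$ would be finite. So $\psi$ is onto.

Let $Q\subset\GL(E)$ be the closed subgroup that normalizes both $\fz'$ and $\ker\psi$. Its action on $\fz'/\ker\psi\cong\fh_j$ is a continuous homomorphism $Q\to\Aut(\fh_j)$. For each $\gamma$, the element $\varphi(\rho(\gamma))$ lies in $Q$ and is sent to $\sigma_j(\gamma)$. By density $\varphi(J)\subset Q$, and the composite $J\to\Aut(\fh_j)$ takes its values in the closed subgroup $H_j$. So $\sigma_j$ extends to $J$, contrary to $(*)$.
\end{proof}

\subsection{Limits of minimal rank}

\begin{proposition}\label{prop:flag}
Under the assumption $(*)$, there is a flag that is recurrent over $J$.
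\end{proposition}

\begin{proof}
Let $\tau:H\to\GL(V)$ be as in Lemma \ref{lem:tau}, and abbreviate $\tau(\sigma(\gamma))$ to $\tau_\gamma$. Let $\cS$ be the closure of
$$\{(\rho(\gamma),[\tau_\gamma])\ |\ \gamma\in\Gamma\}$$
in $J\times\bP(\End V)$. If $(g,[A])$ and $(g',[A'])$ lie in $\cS$ and $AA'\neq0$, then $(gg',[AA'])\in\cS$ by continuity. Let $r$ be the smallest rank of an operator $A$ that occurs in $\cS$. The main point is to show that $r=1$.

\medskip
\emph{Step 1. A subgroup of $\cS$.}
Take $(g_0,[\pi])\in\cS$ with $\pi$ of rank $r$. By irreducibility, $\pi\tau(h)\pi\neq0$ for some $h\in H$. By Zariski density, $\pi\tau_\gamma\pi\neq0$ for some $\gamma$. Replacing $(g_0,[\pi])$ by $(\rho(\gamma)g_0,[\tau_\gamma\pi])$, we may assume that $\pi^2\neq0$. Then $\pi^2$ has rank $r$ by minimality. So $V=W\oplus\ker\pi$, where $W$ is the image of $\pi$.

We identify $\End(W)$ with the space of operators on $V$ that vanish on $\ker\pi$ and take values in $W$. Put
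$$
A(h)=\pi\tau(h)\pi\in\End(W),\qquad C=\cS\cap\big(J\times\bP(\End W)\big).
$$
By minimality of $r$, the set $C$ is contained in $J\times\PGL(W)$, and it is a subsemigroup. Moreover
\begin{equation}\label{eq:inC}
\big(g_0\rho(\gamma)g_0,\ [A(\sigma(\gamma))]\big)\in C\qquad\text{whenever }A(\sigma(\gamma))\neq0 .
\end{equation}

The projection $p:C\to J$ is a closed map, because $C$ is closed in $J\times\bP(\End W)$ and $\bP(\End W)$ is compact. The condition $A(h)\neq0$ defines a non-empty Zariski open subset of $H$. So (\ref{eq:inC}) and Lemma \ref{lem:local} show that $p$ has dense image. Hence $p$ is onto.

The fibre $C_1=p^{-1}(1)$ is a non-empty compact subsemigroup of a topological group, so it is a compact group. For $x\in C$, choose $y\in C$ with $p(y)=p(x)^{-1}$. Then $xy\in C_1$ and $x^{-1}=y(xy)^{-1}\in C$. Thus $C$ is a group, with compact normal subgroup $C_1$ and quotient $J$.

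\medskip
\emph{Step 2. A linear representation of $J$.}
The group $\PGL(W)$ acts on the quadratic forms on the vector space $\End(W)$ by
$$([A]\cdot q)(Y)=q(A^{-1}YA).$$
Let $E$ be the space of $C_1$-invariant forms. Since $C_1$ is compact, $E$ contains a positive definite form $q_0$. Conjugation embeds $\PGL(W)$ as a closed subgroup of $\GL(\End W)$, so the stabilizer of $q_0$ in $\PGL(W)$ is compact.

The group $C$ preserves $E$, and $C_1$ acts trivially on it. We obtain a homomorphism $\varphi:J\to\GL(E)$ with
$$[A]\cdot q=\varphi(g)q\qquad\text{for }(g,[A])\in C,\ q\in E.$$
It is continuous, because $\varphi\circ p$ is continuous and the closed surjection $p$ is a quotient map.

\medskip
\emph{Step 3. The rank is one.}
For $(x,h)\in\GL(E)\times H$, consider the condition
\begin{equation}\label{eq:poly}
q_0\big(\adj(A(h))\,Y\,A(h)\big)=(\det A(h))^2\,\big(\varphi(g_0)\,x\,\varphi(g_0)q_0\big)(Y)
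\end{equation}
for all $Y\in\End(W)$, where the adjugate and the determinant are taken on $W$. This condition is polynomial in $(x,h)$.

It holds at every point $(\varphi(\rho(\gamma)),\sigma(\gamma))$. Indeed, both sides vanish if $A(\sigma(\gamma))=0$, and otherwise it follows from (\ref{eq:inC}) and the definition of $\varphi$. By Lemma \ref{lem:goursat}, it holds at $(1,h)$ for every $h\in H$. So whenever $A(h)$ is invertible on $W$, the class $[A(h)]$ lies in
$$
\Omega=\{a\in\PGL(W)\ |\ a\cdot q_0=\varphi(g_0)^2q_0\}.
$$
This set is a coset of the stabilizer of $q_0$, so it is compact.

The set of $h$ with $A(h)$ invertible is Zariski open and contains $1$, so it is dense in $H$. Consequently, for every $B$ in the closure of $\R\,\tau(H)$ with $\pi B\pi\neq0$, we have $[\pi B\pi]\in\Omega$. In particular $\pi B\pi$ is invertible on $W$.

Let $\pi_0$ be the rank one operator of Lemma \ref{lem:tau}. By irreducibility there are $h,h'\in H$ with $\pi\tau(h)\pi_0\neq0$ and $\pi_0\tau(h')\pi\neq0$. For $B=\tau(h)\pi_0\tau(h')$, the operator $\pi B\pi$ then has rank one. Hence $r=\dim W=1$.

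\medskip
\emph{Step 4. The flag.}
Now $\PGL(W)$ is trivial, so $C=J\times\{[\pi]\}$. For every $g\in J$ there is thus a net $(\gamma_i)$ with
$$\rho(\gamma_i)\to g\qquad\text{and}\qquad[\tau_{\gamma_i}]\to[\pi].$$
Along such a net, $\tau_{\gamma_i}w\to W$ in $\bP(V)$ for every line $w\not\subset\ker\pi$.

The lines of $H/P\subset\bP(V)$ span $V$, so we can take $w\in H/P$. As $H/P$ is closed and invariant, $W$ is a flag. Taking $w=W$ then shows that this flag is recurrent over $J$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $\rho:\Gamma\to J$ be a homomorphism with dense image in a topological group. Let $\sigma:\Gamma\to H=\prod H_j$ be a homomorphism with Zariski dense image in a semisimple group. Suppose that no component $\sigma_j$ extends to $J$. Then for all $n\geq1$, $\kappa\in H^n_{cb}(J)$ and $\lambda\in H^n_{cb}(H)$,
$$
\|\rho^*\kappa+\sigma^*\lambda\|\geq\|\rho^*\kappa\|=\|\kappa^\delta\| .
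$$
\end{theorem}

\begin{proof}
Combine Propositions \ref{prop:flag} and \ref{prop:main}.
\end{proof}

The hypothesis on $\sigma$ is empty when $H$ is trivial. Together with (\ref{eq:full}), this case shows that for a simple group $G$, a representation $\rho:\Gamma\to G$ and $\kappa\in H^n_{cb}(G)$,
\begin{equation}\label{eq:iso}
\|\rho^*\kappa\|=\|\kappa\|\qquad\text{if $\rho(\Gamma)$ is dense or is a lattice.}
\end{equation}

\subsection{Remark}
Some hypothesis on $\sigma$ is needed: if $\sigma=\bar\sigma\circ\rho$, then $\kappa=-\bar\sigma^*\lambda$ makes the left-hand side vanish.

For simple $H$, the theorem is a criterion for continuous extension. If the Zariski dense representation $\sigma$ does not extend to $J$, then
$$\|\sigma^*\lambda\|\leq\|\sigma^*\lambda-\rho^*\kappa\|+\|\rho^*\kappa\|\leq2\,\|\sigma^*\lambda-\rho^*\kappa\| .$$
So $\sigma$ extends as soon as one class $\sigma^*\lambda$ of positive degree and positive seminorm is a limit of classes coming from $J$.

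\section{Applications}

\subsection{Dense representations}
We call two representations $\rho:\Gamma\to G$ and $\rho':\Gamma\to G'$ into simple groups \emph{equivalent} if $\rho'=\theta\circ\rho$ for an isomorphism of Lie groups $\theta:G\to G'$.

We first remove the assumption that $\sigma$ is Zariski dense. For any $\sigma:\Gamma\to H$, let $L$ be the identity component, in the usual topology, of the Zariski closure of $\sigma(\Gamma)$. Put $\Gamma_0=\sigma^{-1}(L)$. This is a normal subgroup of finite index in $\Gamma$.

\begin{theorem}\label{thm:dense}
Let $\rho:\Gamma\to G$ be a representation with dense image in a simple group, and let $\sigma:\Gamma\to H$ be any representation into a semisimple group. Then at least one of the following holds.
\begin{enumerate}
\item There is a continuous surjective homomorphism $\phi:L\to G$ such that $\rho=\phi\circ\sigma$ on $\Gamma_0$.
\item For all $n\geq1$, $\kappa\in H^n_{cb}(G)$ and $\lambda\in H^n_{cb}(H)$,
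$$\|\rho^*\kappa+\sigma^*\lambda\|\geq\|\kappa\| .$$
\end{enumerate}
\end{theorem}

\begin{proof}
Since $G$ is connected and $\Gamma_0$ has finite index, $\rho(\Gamma_0)$ is dense in $G$. The Zariski closure of $\sigma(\Gamma_0)$ has the same dimension as $L$, so it contains $L$.

Let $q:L\to H'$ be the quotient of $L$ by its amenable radical. The group $H'$ is semisimple in our sense. The map $q$ is given by the adjoint action on a quotient of the Lie algebra $\fl$, so it is polynomial. Therefore $\sigma'=q\circ\sigma|_{\Gamma_0}$ has Zariski dense image in $H'$. By (B1), $\lambda|_L=q^*\lambda'$ for some $\lambda'\in H^n_{cb}(H')$.

If no component of $\sigma'$ extends to $G$, apply Theorem \ref{thm:main} to $\Gamma_0$. Restriction to $\Gamma_0$ does not increase the seminorm, so (2) follows from (\ref{eq:full}).

Otherwise $\sigma'_j=\theta\circ\rho$ on $\Gamma_0$ for a continuous homomorphism $\theta:G\to H'_j$. Its image is Zariski dense, so $d\theta(\fg)$ is a non-zero ideal of $\fh'_j$. Both groups are simple with trivial centre, so $\theta$ is an isomorphism. Then (1) holds with $\phi=\theta^{-1}\circ q_j$, where $q_j$ is the $j$-th component of $q$.
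\end{proof}

\begin{corollary}\label{cor:same}
Let $G$ be a simple group and let $\rho,\sigma:\Gamma\to G$ be representations, with $\rho$ dense. If $\|\rho^*\kappa-\sigma^*\kappa\|<\|\kappa\|$ for one class $\kappa\in H^n_{cb}(G)$ with $n\geq1$, then $\rho$ and $\sigma$ are equivalent.
\end{corollary}

\begin{proof}
Case (1) of the theorem holds with $H=G$. By dimension $L=G$. So $\Gamma_0=\Gamma$ and $\phi$ is an automorphism.
\end{proof}

This is the inequality (\ref{eq:intro}). The theorem also compares several representations at once.

\begin{corollary}
Let $\rho_i:\Gamma\to G_i$, $1\leq i\leq k$, be pairwise inequivalent dense representations into simple groups. Let $\kappa_i\in H^n_{cb}(G_i)$ with $n\geq1$. Then
$$\Big\|\sum_{i=1}^k\rho_i^*\kappa_i\Big\|\geq\max_i\|\kappa_i\| .$$
In particular, if all the $\kappa_i$ have positive seminorm, their pull-backs are linearly independent modulo classes of seminorm zero.
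\end{corollary}

\begin{proof}
By symmetry it suffices to bound the sum from below by $\|\kappa_1\|$. Apply Theorem \ref{thm:dense} to $\rho_1$ and $\sigma=(\rho_2,\dots,\rho_k)$, with $\lambda$ the sum of the pull-backs of $\kappa_2,\dots,\kappa_k$ to the product. We must exclude case (1), so suppose that it holds.

The projections $p_j:L\to G_j$ have dense image, hence are onto. Let $\fk_j$ be the kernel of $dp_j$. Each $d\phi(\fk_j)$ is an ideal of $\fg_1$. If all these ideals were equal to $\fg_1$, then $d\phi$ would map $[\fk_2,[\fk_3,\dots,\fk_k]]$ onto $\fg_1$. This is impossible, since that bracket lies in $\bigcap_j\fk_j=0$.

So $d\phi$ vanishes on some $\fk_j$. Then $\phi=\theta\circ p_j$ for an isomorphism $\theta:G_j\to G_1$, and $\rho_1=\theta\circ\rho_j$ on the normal subgroup $\Gamma_0$. For any $\gamma\in\Gamma$, the element $\rho_1(\gamma)^{-1}\theta(\rho_j(\gamma))$ centralizes the dense subgroup $\rho_1(\Gamma_0)$, so it is trivial. Thus $\rho_1$ and $\rho_j$ are equivalent, a contradiction.
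\end{proof}

Lattices can be treated together with dense subgroups. We use two classical theorems for a simple group $G$. By the Borel density theorem \cite{Bo1}, a closed subgroup of finite covolume is Zariski dense, and so it is either $G$ or a lattice. By the strong rigidity theorem of Mostow, Prasad and Margulis (see \cite{Mg}), if $G\neq\PSL(2,\R)$ then every isomorphism between two lattices of $G$ extends to an automorphism of $G$.

\begin{theorem}\label{thm:covolume}
Let $G\neq\PSL(2,\R)$ be a simple group. Let $\rho,\sigma:\Gamma\to G$ be representations, each with image either dense or a lattice. If $\|\rho^*\kappa-\sigma^*\kappa\|<\|\kappa\|$ for one class $\kappa\in H^n_{cb}(G)$ with $n\geq1$, then $\rho$ and $\sigma$ are equivalent.
\end{theorem}

\begin{proof}
Let $J$ and $J'$ be the closures of $\rho(\Gamma)$ and $\sigma(\Gamma)$. Both representations are Zariski dense, and $\|\rho^*\kappa\|=\|\sigma^*\kappa\|=\|\kappa\|$ by (\ref{eq:iso}). By Theorem \ref{thm:main}, $\sigma$ extends to a continuous homomorphism $\theta:J\to J'$. By symmetry, $\rho$ extends to a continuous homomorphism $J'\to J$.

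By density these two maps are inverse to each other. So either $J=J'=G$ and $\theta$ is an automorphism, or $J$ and $J'$ are lattices and strong rigidity applies to $\theta$.
\end{proof}

\subsection{Borel classes and duality}
Let $v_d$ be the maximal volume of a geodesic simplex in the hyperbolic space $\mathbb H^d$. Bucher, Burger and Iozzi \cite{BBI} showed that $H^3_{cb}(\PGL(m,\C))$ is one-dimensional. It is spanned by the bounded Borel class $\beta_m$, where $\beta_2$ is the hyperbolic volume class, and
$$
\|\beta_m\|=\frac{m(m^2-1)}{6}\,v_3,\qquad \iota_m^*\beta_m=\frac{m(m^2-1)}{6}\,\beta_2 .
$$
Here $\iota_m:\PGL(2,\C)\to\PGL(m,\C)$ is the irreducible holomorphic representation.

The \emph{dual} of a representation into $\PGL(m,\C)$ is its composition with the automorphism $\Theta(g)=(g^T)^{-1}$. The class $\beta_m$ is invariant under $\Theta$. For $m=3$ this is made explicit in \cite{FW}, where the difference between the dilogarithm cocycle on flags and its dual is computed as a coboundary. For general $m$ it suffices to note that $\Theta\circ\iota_m$ is conjugate to $\iota_m$ and that $\iota_m^*$ is injective in degree three. In the same way, complex conjugation sends $\beta_m$ to $-\beta_m$, since it commutes with $\iota_m$ and reverses the orientation of $\mathbb H^3$.

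\begin{corollary}\label{cor:borel}
Let $m\geq2$, let $\rho:\Gamma\to\PGL(m,\C)$ be dense, and let $\sigma:\Gamma\to\PGL(m,\C)$ be any representation. The following are equivalent:
\begin{enumerate}
\item $\rho^*\beta_m=\sigma^*\beta_m$;
\item $\|\rho^*\beta_m-\sigma^*\beta_m\|<\frac{m(m^2-1)}{6}\,v_3$;
\item $\sigma$ is conjugate to $\rho$ or to the dual of $\rho$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have just seen that (3) implies (1), and (1) clearly implies (2).

Assume (2). By Corollary \ref{cor:same}, $\sigma=\theta\circ\rho$ for an automorphism $\theta$, which is either holomorphic or antiholomorphic. In the second case $\sigma^*\beta_m=-\rho^*\beta_m$, and the distance in (2) would be $2\|\beta_m\|$ by (\ref{eq:iso}). So $\theta$ is holomorphic. It is then inner, or the composition of $\Theta$ with an inner automorphism.
\end{proof}

The same argument applies to $G=\Isom^+(\mathbb H^d)$ for $d\geq2$. Its bounded volume class $\vol_d$ has seminorm $v_d$ by the theorem of Gromov and Thurston (see \cite{Gr}). Its automorphisms are conjugations by isometries, and those that reverse the orientation change the sign of $\vol_d$. We obtain the following.

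\begin{corollary}
Let $d\geq2$ and let $\rho,\sigma:\Gamma\to\Isom^+(\mathbb H^d)$ be representations, with $\rho$ dense. Either $\sigma$ is conjugate to $\rho$ in $\Isom^+(\mathbb H^d)$, or $\|\rho^*\vol_d-\sigma^*\vol_d\|\geq v_d$.
\end{corollary}

For $d=3$ this is the complete invariance that was left open in \cite{Fa}.

\subsection{Volume classes in higher rank}
From now on $G$ is either a simple group of real rank at least three other than $\PSL(4,\R)$, or the isometry group of a quaternionic hyperbolic space of quaternionic dimension at least two, or that of the Cayley hyperbolic plane. All these groups have property (T) (see \cite{BHV}). Let $X=G/K$ be the symmetric space, $d$ its dimension, $\omega$ its volume form, and $o\in X$ a base point.

Each tuple $(x_0,\dots,x_k)$ of points of $X$ spans a $C^1$ simplex $\st(x_0,\dots,x_k)$. These simplices depend continuously on the tuple and are compatible with faces and with all isometries. We need the following property.

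\begin{itemize}
\item[(S)] The simplices of dimensions $d-1$ and $d$ have volume, counted with multiplicity, at most a constant $C_X$.
\end{itemize}

In rank one we take geodesic simplices, whose volumes are uniformly bounded in each dimension at least two \cite{IY}. In higher rank we take barycentric simplices, built from the canonical measures on the Furstenberg boundary. Lafont and Wang (\cite{LW}, Proposition 2.3 and Theorem 3.1) bound their Jacobians in all dimensions from $d-\operatorname{rank}(X)+2$ to $d$, for irreducible $X$ other than the symmetric spaces of $\PSL(3,\R)$ and $\PSL(4,\R)$. This gives (S).

The homogeneous cocycle
$$(g_0,\dots,g_d)\mapsto\int_{\st(g_0o,\dots,g_do)}\omega$$
defines the \emph{bounded volume class} $\vol\in H^d_{cb}(G)$. Its seminorm is positive, since it pairs non-trivially with the fundamental class of a closed quotient of $X$. An automorphism of $G$ multiplies $\vol$ by $1$ or $-1$, according to whether it preserves or reverses the orientation of $X$.

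The next lemma uses the bounded primitive argument that appears in rank one in \cite{KK}.

\begin{lemma}\label{lem:vanish}
If the image of $\rho:\Gamma\to G$ is neither dense nor a lattice, then $\|\rho^*\vol\|=0$.
\end{lemma}

\begin{proof}
Let $J$ be the closure of $\rho(\Gamma)$. By the Borel density theorem, $J\backslash G$ has no finite invariant measure. Let $\mathcal E$ be the Banach lattice of bounded functions on $J\backslash G$ on which the right translations $R_g$ act continuously in norm.

There is no invariant mean on $\mathcal E$. Indeed, by \cite{E} such a mean would give almost invariant vectors in $L^2(J\backslash G)$. Property (T) would then give an invariant vector, and hence a finite invariant measure.

It follows that the constant function $1$ lies in the closed span of the functions $R_gf-f$ with $f\in\mathcal E$. Otherwise the Hahn--Banach theorem would give an invariant functional with value $1$ at $1$, whose positive part would be a non-zero multiple of an invariant mean.

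Smooth vectors are dense in $\mathcal E$, and every element of $G$ is a product of exponentials. For a smooth vector $f$ and a left invariant vector field $Y$ we have
$$R_{\exp Y}f-f=Y\int_0^1R_{\exp tY}f\,dt .$$
So for every $\varepsilon>0$ there are finitely many smooth vectors $f_i\in\mathcal E$ and elements $Y_i\in\fg$ such that $u=\sum Y_if_i$ satisfies $|1-u|\leq\varepsilon$.

Let $\mu$ be the bi-invariant volume form of $G$ whose integral along the fibres of $G\to X$ is $\omega$. By Cartan's formula,
$$u\,\mu=d\Big(\sum f_i\,\iota_{Y_i}\mu\Big).$$
Integrating along the compact fibres gives $\bar u\,\omega=d\alpha$. Here $\bar u$ is the average of $u$ over $K$, and $\alpha$ is a smooth bounded $J$-invariant $(d-1)$-form on $X$.

By (S), integrating $\alpha$ over the simplices $\st(\rho(\gamma_0)o,\dots,\rho(\gamma_{d-1})o)$ defines a bounded cochain of $\Gamma$. By Stokes' formula, its coboundary differs from the pulled back volume cocycle by the integral of $(1-\bar u)\,\omega$. So $\|\rho^*\vol\|\leq\varepsilon C_X$ for every $\varepsilon>0$.
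\end{proof}

\begin{theorem}\label{thm:volume}
Let $G$ be as above, let $\Gamma$ be any group, and let $\rho,\sigma:\Gamma\to G$ be any representations.
\begin{enumerate}
\item If $\rho(\Gamma)$ is dense or a lattice, then $\|\rho^*\vol\|=\|\vol\|$. Otherwise $\|\rho^*\vol\|=0$.
\item The distance $\|\rho^*\vol-\sigma^*\vol\|$ is either zero or at least $\|\vol\|$.
\item The distance is zero if and only if either both classes have seminorm zero, or $\sigma=\theta\circ\rho$ for an automorphism $\theta$ of $G$ that preserves the orientation of $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is (\ref{eq:iso}) together with Lemma \ref{lem:vanish}.

For (2) and (3) there are three cases. If both classes have seminorm zero, the distance is zero. If exactly one does, the distance is $\|\vol\|$.

If neither does, Theorem \ref{thm:covolume} applies. Either the distance is at least $\|\vol\|$, or $\sigma=\theta\circ\rho$ for an automorphism $\theta$. In the latter case $\sigma^*\vol=\pm\rho^*\vol$. The distance is then $0$ if $\theta$ preserves the orientation and $2\|\vol\|$ if it reverses it.
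\end{proof}

\subsection{Remark}
The restriction on $G$ enters only through Lemma \ref{lem:vanish}, apart from the exclusion of $\PSL(2,\R)$ in Theorem \ref{thm:covolume}. We have not proved that lemma in real rank two or for $\PSL(4,\R)$. It is false for $\PGL(2,\C)$, where a Kleinian group with a degenerate end has a volume class of seminorm $v_3$ (see \cite{So}). Theorems \ref{thm:main} and \ref{thm:dense} hold for all simple groups.

\end{document}
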